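\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[left=3cm,right=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal C}
\newcommand{\Net}{\mathcal N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\bC}{\mathbf C}
\newcommand{\bF}{\mathbf F}
\newcommand{\be}{\mathbf e}
\newcommand{\bt}{\mathbf t}
\newcommand{\bn}{\mathbf n}
\newcommand{\wto}{\stackrel{*}{\rightharpoonup}}
\renewcommand{\d}{\,\mathrm d}
\DeclareMathOperator{\spt}{spt}
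\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The diffuse Willmore energy in the plane]{The $\Gamma$-limit of the diffuse Willmore energy in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the $\Gamma$-limit of De Giorgi's diffuse Willmore functional in two dimensions on the whole of $L^1$. Previously it was known at smooth sets and at special non-smooth configurations.

We prove that a measure is a limit of phase fields with bounded diffuse length and Willmore energy if and only if it is an integral varifold with square integrable curvature whose tangent cones can be assembled from entire solutions of the Allen--Cahn equation. Every such varifold is attained with convergence of the energy. The condition on the cones is a true restriction: a doubled triple junction never occurs. For the sine-Gordon potential, the limits are exactly the finite systems of closed immersed $W^{2,2}$-curves.

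As an application, we obtain the full $\Gamma$-limit and the convergence of minimisers for the model of confined connected interfaces of Dondl, Lemenant and Wojtowytsch, in the plane and for penalty exponents below one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article, we identify the sharp interface problem behind the standard phase field model for elastic curves. The model replaces length and Euler's elastica energy, which is the one-dimensional Willmore energy, by
\begin{equation}\label{eq energies}
S_\eps(u)=\frac1{c_0}\int \frac\eps2|\nabla u|^2+\frac1\eps W(u)\d z,\qquad
\W_\eps(u)=\frac1{c_0\eps}\int\Big(\eps\Delta u-\frac1\eps W'(u)\Big)^2\d z,
\end{equation}
where $W$ is a double-well potential. It originates in a conjecture of De Giorgi \cite{DG}. By the work of Bellettini and Paolini \cite{BP} and of R\"oger and Sch\"atzle \cite{RS}, the sum $\W_\eps+S_\eps$ has the expected $\Gamma$-limit at sets with $C^2$-boundary.

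This does not determine the behaviour of minimisers, because sequences of bounded energy need not converge to smooth sets. A case in point is the problem of Dondl, Lemenant and Wojtowytsch \cite{DLW}, in which a long connected interface is packed into a small container and must be expected to touch itself. Their convergence theorem is stated at embedded boundaries, and they leave open what happens elsewhere. We therefore ask: {\it Which interfaces are limits of phase fields of bounded energy, and how much energy is needed to produce them?}

We answer this in the plane. The energy needed is always $\int|H|^2\d\mu$, where $\mu$ is the limiting varifold and $H$ its curvature. Junctions and multiple layers carry no extra cost. However, not every junction is possible. The possible ones are the asymptotic cones of entire solutions of $\Delta U=W'(U)$, together with the cones obtained from these by repeatedly forming a finite net of straight lines and shrinking it to a point. There is no further obstruction, local or global.

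Two difficulties have to be overcome. First, a junction may form on several length scales, and the phase fields satisfy neither an equation nor a stability condition. We show that the force transmitted along each arm is conserved between scales, and argue by induction on the number of arms. Second, the limit may have infinitely many junctions and a singular set of positive length. We show that it can nevertheless be approximated in energy by finite networks which use only its own tangent cones.

Section \ref{section fields} contains the definitions and the main results. All proofs are given in section \ref{section proofs}, and section \ref{section conclusions} describes what is not covered here. We first review earlier work.

\subsection{Junctions and Phase Fields}

The $L^1$-lower semi-continuous envelope of the elastica energy of smooth sets was studied by Bellettini, Dal Maso and Paolini \cite{BDP} and by Bellettini and Mugnai \cite{BM}. It allows tangential contact but no crossings. Mugnai \cite{Mu} showed that it is not the $\Gamma$-limit of $\W_\eps+S_\eps$, since saddle solutions produce crossings at no cost. Modified functionals which exclude crossings are investigated in \cite{Be,Mu,ERR}.

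For the unmodified functional, crossing and colliding interfaces are discussed in \cite{ERR,BMO,Zw}. R\"atz and R\"oger \cite{RR} state as an open problem the characterisation of the domain of the $\Gamma$-limit and of its values at non-smooth configurations. They also record the conjecture that the limit is a varifold version of the Willmore energy which is additive on unions. Our results solve the planar problem and confirm this form of the limit. They also show that its domain is smaller than integrality and parity alone would suggest.

\subsection{Further Context}

Kowalczyk, Liu and Pacard \cite{KLP} proved that two lines crossing at any angle form the asymptotic cone of an entire solution. Wang \cite{Wa}, building on Gui \cite{Gu}, showed that solutions with linear energy growth and finite Morse index have ends of multiplicity one. We need this without the index assumption, and prove it in Lemma \ref{lemma ends}.

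For the sine-Gordon potential, Liu and Wei \cite{LW} classified the solutions with finitely many ends. Chodosh and Mantoulidis \cite{CM} used this to show that critical points of bounded energy and index on a surface converge to immersed geodesics. Our descent through the scales of a junction is inspired by theirs, although the curvature estimates which they obtain from stability are not available here. Finally, our description of varifolds with square integrable curvature is in the spirit of the work of Allard and Almgren \cite{AA} on the stationary case.

\section{Phase Fields}\label{section fields}

\subsection{General Background}

Throughout, $W\in C^\infty(\R)$ is even and non-negative, and
\[
W(1)=0,\qquad W'<0\text{ on }(0,1),\qquad W''(0)<0,\qquad \inf_{[1,\infty)}W''>0.
\]
The standard example is $W(u)=(u^2-1)^2/4$. We set $c_0=\int_{-1}^1\sqrt{2W}$. The optimal profile $q$ solves $q'=\sqrt{2W(q)}$ with $q(0)=0$. Points of the plane are written $z=(x,y)$.

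The container $\Omega\subset\R^2$ is open, bounded and convex, with $0\in\Omega$. We set $X=-1+W^{2,2}_0(\Omega)$. In statements on $\Gamma$-convergence, all functionals are $+\infty$ on $L^1(\Omega)\setminus X$. More generally, a \emph{phase field} is a function $u\in W^{2,2}_{loc}(\R^2)$ which equals $-1$ outside a compact set. We associate with it
\begin{gather*}
e_\eps=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\qquad
\xi_\eps=\frac\eps2|\nabla u|^2-\frac{W(u)}\eps,\qquad
v_\eps=-\eps\Delta u+\frac{W'(u)}\eps,\\
\mu_\eps=c_0^{-1}e_\eps\,\mathcal L^2,\qquad T_\eps=e_\eps\,\mathrm{Id}-\eps\nabla u\otimes\nabla u.
\end{gather*}
The stress tensor $T_\eps$ has eigenvalues $e_\eps$ and $-\xi_\eps$, and $\Div T_\eps=v_\eps\nabla u$. Along sequences $(u_j,\eps_j)$ we use the index $j$ for these quantities.

For a measure $\mu$ we write $\mu^{p,r}(A)=r^{-1}\mu(p+rA)$. Replacing $(u,\eps)$ by $(u(p+r\,\cdot),\eps/r)$ turns $\mu_\eps$ into $\mu_\eps^{p,r}$ and multiplies the diffuse Willmore energy by $r$.

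An \emph{entire solution} is a solution $U:\R^2\to[-1,1]$ of $\Delta U=W'(U)$. It satisfies Modica's inequality $|\nabla U|^2\le 2W(U)$ \cite{Mo1} and the standard decay estimate (see e.g.\ \cite{KLP})
\begin{equation}\label{eq decay}
1-|U(z)|+\sum_{k=1}^3|D^kU(z)|\le Ce^{-c\,\dist(z,\{U=0\})}.
\end{equation}

\subsection{Varifolds and Junctions}

Let $\mu=\theta\,\Hh^1|_M$ be a Radon measure on $\R^2$, where $M$ is countably $1$-rectifiable with unit tangent $\bt$ and $\theta$ is integer-valued. We call $\mu$ an \emph{elastic varifold} if
\[
\Div(\bt\otimes\bt\,\mu)=H\mu\qquad\text{with}\qquad \W(\mu):=\int|H|^2\d\mu<\infty.
\]
Then $H\perp\bt$ almost everywhere \cite[Chapter 5]{Br}. The curvature is also local: the curvatures of two elastic varifolds agree $\Hh^1$-almost everywhere on the set where both have positive multiplicity \cite{LM}.

A \emph{cone of order} $N\ge2$ is a measure $\bC=\sum_{i=1}^N\Hh^1|_{\R_+\be_i}$, where the \emph{directions} $\be_i$ are unit vectors with $\sum_i\be_i=0$. Repetitions are allowed.

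We use the following consequences of the monotonicity formula and of Allard's compactness theorem \cite{Al}. For an elastic varifold, the limit $N(p)=\lim_{r\to0}\mu(B_r(p))/r$ exists everywhere and is locally bounded, and $\mu=\frac12N\,\Hh^1|_{\spt\mu}$. For $p\in\spt\mu$, every subsequential limit of $\mu^{p,r}$ as $r\to0$ is a cone of order $N(p)$, called a \emph{tangent cone}. If elastic varifolds of bounded energy converge as measures, then they converge as varifolds, and their supports converge locally in Hausdorff distance. If $H=0$, then $\mu(B_r(p))/r$ is non-decreasing, and it is a positive constant only if $\mu$ is a cone with vertex $p$.

A \emph{network} $\Net$ is a finite abstract graph whose edges are realised as regular $W^{2,2}$-curves. The ends of edges belonging to one vertex must lie at the same point, and their outgoing unit tangents must sum to zero. These tangents form the \emph{cone of the vertex}. Edges may cross or overlap. We write $\mu_\Net$ for the sum of the length measures of the edges, and $\W(\Net)$ for the sum of their elastica energies.

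A \emph{straight net} is defined in the same way, but its edges are segments or half-lines. The directions of the half-lines form its \emph{asymptotic cone}.

\begin{definition}
Let $\J_0$ be the set of cones $\bC$ for which there is an entire solution $U$ such that the measures $\mu_\eps$ of $U(\cdot/\eps)$ converge to $\bC$ as $\eps\to0$. Let $\J_{k+1}\supset\J_k$ be the set of asymptotic cones of straight nets all of whose vertices have cones in $\J_k$. The cones in $\J=\bigcup_k\J_k$ are called \emph{admissible}.

We denote by $\A$ the class of elastic varifolds supported in $\overline\Omega$ all of whose tangent cones are admissible. If $u=\chi_E-\chi_{E^c}$ for a set $E\subset\Omega$ of finite perimeter in $\R^2$, we put
\[
\A(u)=\big\{\mu\in\A\ :\ \{\theta\text{ is odd}\}=\partial^*E\text{ up to an }\Hh^1\text{-null set}\big\}.
\]
For all other $u\in L^1(\Omega)$ we put $\A(u)=\emptyset$.
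\end{definition}

A line belongs to $\J_0$, so every finite sum of lines through the origin belongs to $\J_1$. The main theorem of \cite{KLP} shows that
\begin{equation}\label{eq crossing}
\text{the sum of two distinct lines through the origin belongs to }\J_0.
\end{equation}

\subsection{Connectedness}

We recall the functional of \cite{DLW}, in the version without a bound on the length of connecting sets. Fix $-1<\rho_1<\rho_2<1$ and continuous functions $F,\phi\ge0$ such that $F=0$ on $[\rho_1,\rho_2]$, $F(\pm1)>0$ and $\{\phi>0\}=(\rho_1,\rho_2)$. Let $d^{F(u)}(z,z')$ be the infimum of $\int_KF(u)\d\Hh^1$ over connected sets $K$ containing $z$ and $z'$. For $S,\sigma,\kappa>0$ set
\begin{gather*}
C_\eps(u)=\frac1{\eps^2}\int_\Omega\int_\Omega\phi(u(z))\,\phi(u(z'))\,d^{F(u)}(z,z')\d z\d z',\\
\E_\eps=\W_\eps+\eps^{-\sigma}(S_\eps-S)^2+\eps^{-\kappa}C_\eps.
\end{gather*}

\subsection{Main Results}

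The first two theorems characterise the limits of phase fields of bounded energy.

\begin{theorem}\label{theorem lower}
Let $\eps_j\to0$ and $u_j\in X$ with $\sup_j(\W_{\eps_j}+S_{\eps_j})(u_j)<\infty$. Then along a subsequence $u_j\to u$ in $L^1(\Omega)$ and $\mu_j\wto\mu$, where $\mu\in\A(u)$ and $\W(\mu)\le\liminf_j\W_{\eps_j}(u_j)$.
\end{theorem}

\begin{theorem}\label{theorem upper}
For every $\mu\in\A$ there are $u_\eps\in X$ such that $\mu_\eps\wto\mu$ and $\W_\eps(u_\eps)\to\W(\mu)$ as $\eps\to0$.
\end{theorem}

For the quartic potential, the integrality of $\mu$ and the inequality in Theorem \ref{theorem lower} are due to \cite{RS}. The new point in that theorem is the admissibility of the tangent cones. Together, the two statements give our main result. We use the convention $\min\emptyset=+\infty$.

\begin{theorem}\label{theorem gamma}
For every $u\in L^1(\Omega)$,
\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0}\,(\W_\eps+S_\eps)(u)=\min_{\mu\in\A(u)}\int1+|H|^2\d\mu.
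\]
\end{theorem}

The next result shows that admissibility cannot be omitted, for any potential.

\begin{theorem}\label{theorem cones}
\begin{enumerate}
\item Admissible cones have even order, and $\J$ is closed under sums and limits.
\item A cone of order at most six is admissible if and only if it is a sum of lines or belongs to $\J_0$.
\item Let $\mathbf Y$ be the cone of three rays at angles $2\pi/3$. Then $2\mathbf Y$ is not admissible, and neither is any cone close to it.
\item There is a set $E\Subset\Omega$ such that $\Hh^1|_{\partial E}$ is an elastic varifold, but the $\Gamma$-limit at $\chi_E-\chi_{E^c}$ is strictly larger than $\int_{\partial E}1+|H|^2\d\Hh^1$.
\end{enumerate}
\end{theorem}

In particular $\A$ is closed under sums, and by locality $\W$ is additive on it. For one potential, the limit can be written without any reference to entire solutions.

\begin{theorem}\label{theorem sg}
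Suppose that $W(u)=(1+\cos\pi u)/\pi^2$ for $|u|\le1$. Then $\J$ consists exactly of the sums of lines. A measure $\mu$ belongs to $\A$ if and only if it is the sum of the length measures of finitely many closed regular $W^{2,2}$-curves in $\overline\Omega$. In this case $\W(\mu)$ is the sum of their elastica energies.
\end{theorem}

Finally we return to general $W$ and to connected interfaces.

\begin{theorem}\label{theorem connected}
Let $S,\sigma>0$ and $0<\kappa<1$. For every $u\in L^1(\Omega)$,
\[
\Gamma(L^1(\Omega))\text{-}\lim_{\eps\to0}\E_\eps(u)=\min\big\{\W(\mu):\mu\in\A(u),\ \mu(\overline\Omega)=S,\ \spt\mu\text{ connected}\big\}.
\]
If $\E_\eps(u_\eps)-\inf\E_\eps\to0$, then the measures $\mu_\eps$ subconverge to a minimiser of $\W$ among the elements of $\A$ with mass $S$ and connected support, and $\inf\E_\eps$ converges to the minimal value.
\end{theorem}

\begin{remark}
It is suggested in \cite{DLW} that the term $C_\eps$ might prevent saddles when $0\notin\spt\phi$. By Theorem \ref{theorem connected}, it does not do so for $\kappa<1$.
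\end{remark}

\section{Proofs}\label{section proofs}

We begin by deducing Theorem \ref{theorem gamma} from Theorems \ref{theorem lower} and \ref{theorem upper}. Section \ref{section aux1} then treats phase fields and entire solutions, and section \ref{section aux2} treats varifolds and networks. The two are combined in section \ref{section main proofs}.

\subsection{\texorpdfstring{Proof of $\Gamma$-Convergence}{Proof of Gamma-Convergence}}\label{section gamma}

\begin{proof}[Proof of the $\liminf$-inequality]
Let $u_\eps\to u$ with finite lower limit of the energies, and apply Theorem \ref{theorem lower} to a subsequence which realises it. Since all measures are supported in $\overline\Omega$, their masses converge. We obtain $\mu\in\A(u)$ with $\W(\mu)+\mu(\overline\Omega)\le\liminf(\W_\eps+S_\eps)(u_\eps)$.
\end{proof}

\begin{proof}[Proof of the $\limsup$-inequality]
Let $\mu\in\A(u)$ and take $u_\eps$ from Theorem \ref{theorem upper}. By Theorem \ref{theorem lower}, every subsequence has an $L^1$-limit point $u'$ with $\mu\in\A(u')$. The functions $u$ and $u'$ take the values $\pm1$ and have the same jump set. Hence $uu'\in BV_{loc}(\R^2)$ has no jumps and is constant. It equals $1$ outside $\Omega$, so $u'=u$ and $u_\eps\to u$.

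The $\Gamma$-limit thus equals the infimum over $\A(u)$. Applying the first part to a recovery sequence shows that the infimum is attained when it is finite.
\end{proof}

\subsection{Auxiliary Results I}\label{section aux1}

For the quartic potential, most of the first three statements below are known in some form \cite{RS,NT,DLW}. We give short proofs because we need other potentials and the parity of the multiplicity. The starting point is an identity which is special to the plane.

\begin{lemma}\label{lemma discrepancy}
Let $u$ be a phase field, $\tilde T_\eps=c_0^{-1}(T_\eps+(\xi_\eps)_+\mathrm{Id})$ and $\tilde\mu_\eps=\operatorname{tr}\tilde T_\eps\,\mathcal L^2$. Then $c_0\tilde T_\eps\ge(\xi_\eps)_-\mathrm{Id}$ and $\mu_\eps\le\tilde\mu_\eps\le2\mu_\eps$. With $\Lambda=(8\W_\eps(u))^{1/2}$, every open set $A$ satisfies
\begin{equation}\label{eq discrepancy}
\int_A|\nabla(\xi_\eps)_+|\le\frac{c_0}2\Lambda\,\mu_\eps(A)^{1/2},\qquad \int_A|\Div\tilde T_\eps|\le\Lambda\,\mu_\eps(A)^{1/2}.
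\end{equation}
Moreover, $r\mapsto(\tilde\mu_\eps(B_r(p))/r)^{1/2}+\Lambda r^{1/2}$ is non-decreasing for every $p$.
\end{lemma}

\begin{proof}
The first two claims follow from the eigenvalues of $T_\eps$. For the first estimate in \eqref{eq discrepancy} we may assume that $u$ is smooth, by mollification and lower semi-continuity. Where $\nabla u\ne0$, write locally $\nabla u=|\nabla u|(\cos\vartheta,\sin\vartheta)$. Then
\[
\nabla\xi_\eps+v_\eps\nabla u=\eps\,(D^2u\,\nabla u-\Delta u\,\nabla u)=\eps|\nabla u|^2\,(-\partial_y\vartheta,\partial_x\vartheta).
\]
So $(\nabla\xi_\eps+v_\eps\nabla u)/(\eps|\nabla u|^2)$ is divergence-free in $\{\nabla u\neq0\}$. For $\delta>0$, the function $(\xi_\eps-\delta)_+$ has compact support in this set. Testing with it, using the Cauchy--Schwarz inequality and letting $\delta\to0$, we get
\[
\int_{\{\xi_\eps>0\}}\frac{|\nabla\xi_\eps|^2}{\eps|\nabla u|^2}\le\int\frac{v_\eps^2}\eps.
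\]
Since $\eps|\nabla u|^2\le2e_\eps$ and $\Div T_\eps=v_\eps\nabla u$, both estimates follow from Cauchy--Schwarz.

Finally let $m(r)=\tilde\mu_\eps(B_r(p))$. Testing with $z-p$ on $B_r(p)$ and using $\tilde T_\eps\ge0$ gives $m\le rm'+r\Lambda m^{1/2}$. This is the asserted monotonicity.
\end{proof}

Fix $\tau_0\in(0,1/2)$ such that $W$ is convex on $[1-\tau_0,\infty)$.

\begin{lemma}\label{lemma basic}
The following hold for phase fields and $0<\tau\le\tau_0$.
\begin{enumerate}
\item We have $|u|\le1+C(\eps\W_\eps(u))^{1/2}$. If $\eps_j\W_{\eps_j}(u_j)\to0$ and $z_j\in\R^2$, then $u_j(z_j+\eps_j\,\cdot)$ subconverges in $W^{2,2}_{loc}$ to an entire solution.
\item There is $c_\tau>0$ such that $|u(z)|\le1-\tau$, $r\ge\eps$ and $r\W_\eps(u)\le c_\tau$ imply $\mu_\eps(B_r(z))\ge c_\tau r$.
\item For $\zeta\in C^1_c(\R^2;[0,1])$ and $m=\mu_\eps(\spt\zeta)$,
\[
\int_{\{|u|\ge1-\tau\}}\zeta^2\d\mu_\eps\le4\tau\int_{\{|u|<1-\tau\}}\zeta^2\d\mu_\eps+C\eps\big((\W_\eps(u)\,m)^{1/2}+\|\nabla\zeta\|_\infty m\big).
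\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $U=u(z+\eps\,\cdot)$ and $f=\Delta U-W'(U)$, so that $\|f\|_{L^2}^2=c_0\eps\W_\eps(u)$. By Kato's inequality, the compactly supported function $w=(|U|-1)_+$ satisfies $-\Delta w+cw\le|f|$. The fundamental solution of $-\Delta+c$ lies in $L^2(\R^2)$, hence $w\le C\|f\|_{L^2}$. The rest follows from interior elliptic estimates.

(2) If $\eps\W_\eps(u)\le1$, the same estimates give a uniform H\"older bound for $U$. Thus $\mu_\eps(B_\eps(z))/\eps$ is bounded below in terms of $\tau$. Now use the monotonicity in Lemma \ref{lemma discrepancy}.

(3) We use a test function as in \cite{HT}. Let $g$ be odd and continuous, equal to $s-1$ for $s\ge1-\tau$, and linear on $[-1+\tau,1-\tau]$. Then
\[
\int\zeta^2\Big(\eps g'(u)|\nabla u|^2+\frac{W'(u)g(u)}\eps\Big)=\int\zeta^2v_\eps g(u)-2\eps\int\zeta g(u)\nabla\zeta\cdot\nabla u.
\]
Everywhere we have $W'g\ge0$, $g'\ge-2\tau$ and $g^2\le CW$. For $|s|>1-\tau$ we have $g'=1$ and $W'g\ge W$. The claim follows by applying Cauchy--Schwarz on the right.
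\end{proof}

\begin{prop}\label{prop compactness}
Let $u_j$ be phase fields with $\eps_j\to0$, $\sup_j\W_{\eps_j}(u_j)<\infty$ and $\mu_j\wto\mu$. Then $\mu$ is an elastic varifold, $\W(\mu)\le\liminf_j\W_{\eps_j}(u_j)$, and
\[
\xi_j\to0\text{ in }L^1_{loc},\qquad c_0^{-1}T_j\wto\bt\otimes\bt\,\mu,\qquad |u_j|\to1\text{ locally uniformly off }\spt\mu.
\]
A subsequence of $u_j$ converges in $L^1_{loc}$ to a function $\chi_E-\chi_{E^c}$, and $\partial^*E=\{\theta\text{ is odd}\}$ up to an $\Hh^1$-null set.
\end{prop}

\begin{proof}
{\bf Step 1.} The uniform convergence follows from Lemma \ref{lemma basic}(1),(2). By \eqref{eq discrepancy}, $(\xi_j)_+$ is bounded in $W^{1,1}_{loc}$, hence in $L^2_{loc}$. The area of $\{|u_j|<1-\tau\}$ tends to zero locally. On the complement we use $\xi_j\le e_j$ and Lemma \ref{lemma basic}(3). Letting $\tau\to0$ gives $(\xi_j)_+\to0$ in $L^1_{loc}$.

By Lemma \ref{lemma basic}(3), every point of $\spt\mu$ is a limit of points where $|u_j|<1-\tau_0$. By (2), $\mu$ has positive lower density there. Diagonalising $\tilde T_j$, we regard it as the stress tensor of a general $1$-varifold with weight $\tilde\mu_j$. By \eqref{eq discrepancy}, any limit of these varifolds has locally bounded first variation. It has positive density, so it is rectifiable by Allard's rectifiability theorem \cite{Al}. Its stress tensor therefore has rank one, and $c_0\tilde T_j\ge(\xi_j)_-\mathrm{Id}$ forces $(\xi_j)_-\to0$.

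Consequently $c_0^{-1}T_j\wto\bt\otimes\bt\,\mu$ and $c_0^{-1}\eps_j|\nabla u_j|^2\wto\mu$. Applying Cauchy--Schwarz to $\Div T_j=v_j\nabla u_j$ gives $H\in L^2(\mu)$ with the stated bound. The $L^1$-compactness and the inequality $\Hh^1|_{\partial^*E}\le\mu$ are classical \cite{Mo2}.

{\bf Step 2.} It remains to prove integrality and parity. At $\mu$-almost every point, the blow-ups of $\mu$ converge to a line with multiplicity $\theta$. Those of $\chi_E-\chi_{E^c}$ converge to constants $u^\pm$ on its two sides, which differ exactly if the point lies in $\partial^*E$. After passing to a diagonal sequence, we may thus assume that $\mu=\theta\Hh^1|_{\{y=0\}}$, that $\W_{\eps_j}(u_j)\to0$, and that $u_j\to u^\pm$ locally uniformly in $\{\pm y>0\}$.

Since $(T_j)_{22}=\eps_j(\partial_xu_j)^2-\xi_j$, Step 1 gives $\eps_j(\partial_xu_j)^2\to0$ in $L^1_{loc}$. For a cut-off function $\chi(y)$ equal to $1$ near $0$, the derivative of $x\mapsto\int\chi\,(T_j)_{11}\d y$ tends to zero in $L^1_{loc}$. Hence $\int_{-1}^1e_j\d y\to c_0\theta$ in $L^1(-1,1)$. Fix $\tau$. By Lemma \ref{lemma basic}(3) and Chebyshev's inequality, there are slices $\{x_j\}\times(-1,1)$ on which
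\[
\int e_j\d y\to c_0\theta,\qquad\int\eps_j(\partial_xu_j)^2+|\xi_j|\d y\to0,\qquad\int_{\{|u_j|\ge1-\tau\}}e_j\d y\le C\tau\theta.
\]

Blow up at points of these slices where $|u_j|\le1-\tau$. By Lemma \ref{lemma basic}(1) and the trace theorem, the restrictions to the slices subconverge in $W^{1,2}_{loc}(\R)$ to a smooth solution of $|U'|=\sqrt{2W(U)}$. This is a translate of $\pm q$. Let $q(L)=1-\tau/2$. For large $j$, the set $\{|u_j|\le1-\tau\}$ in the slice is therefore covered by disjoint intervals of length $2L\eps_j$, centred at zeros, on each of which the rescaled function is $W^{1,2}$-close to $\pm q$.

Along a subsequence, the number $k$ of these intervals is constant. It is odd exactly if $u^+\ne u^-$, and $\theta=k(1+O(\tau))+O(\tau\theta)$. Letting $\tau\to0$ completes the proof.
\end{proof}

These arguments also apply to $u=U(\cdot/\eps)$ for an entire solution $U$. In that case $v_\eps=0$, $|u|\le1$, and $(\xi_\eps)_+=0$ by Modica's inequality.

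We next describe the ends of such solutions. Step 1 below takes the place of the stability assumption in \cite{Wa}. Step 2 is a shortened variant of the arguments of \cite{Gu,Wa}.

\begin{lemma}\label{lemma ends}
Let $U$ be an entire solution with cone $\bC\in\J_0$. On every closed sector containing no direction of $\bC$, $U$ converges exponentially to $1$ or $-1$. The directions of $\bC$ are distinct. If $(1,0)$ is one of them, then for some $t\in\R$, some $\beta>0$ and a choice of sign,
\[
U(x,y)=\pm q(y-t)+O(e^{-cx})\qquad\text{for }|y|\le\beta x.
\]
Both asymptotics hold with two derivatives. In particular, $\bC$ has even order.
\end{lemma}

\begin{proof}
By Proposition \ref{prop compactness}, zeros $z$ of $U$ satisfy $\dist(z,\spt\bC)=o(|z|)$. The first claim then follows from \eqref{eq decay}. Let $\be=(1,0)$ have multiplicity $m$, and let $\Sigma=\{|y|\le2\beta x\}$ contain no other direction. We write $T$ and $\xi$ for the quantities with $\eps=1$.

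{\bf Step 1.} As $\Div T=0$, there is $G:\R^2\to\R^2$ with $\partial_yG=T(1,0)$ and $\partial_xG=-T(0,1)$. For every $\beta'>0$, the map $G$ converges exponentially to constants $G^\pm$ in the sectors $\{\beta'x\le\pm y\le2\beta x\}$. Averaging over vertical segments and using the convergence of the stress, we find
\begin{equation}\label{eq flux end}
G^+-G^-=c_0m\,\be.
\end{equation}

Let $z_j=(x_j,y_j)\to\infty$ be zeros in $\Sigma$ such that $U(z_j+\cdot)\to U_\infty$. Fix $w\in\R^2$ and $0<\gamma<\beta$. Consider the segment of slope $\gamma$ through $z_j+w$ between the abscissae $x_j/2$ and $3x_j/2$. Let $\mathbf s$ be its unit tangent and $\bn=(\gamma,-1)/\sqrt{1+\gamma^2}$. Since $y_j=o(x_j)$, its end points lie in sectors of the above form on opposite sides of the axis. Integrating along the segment gives
\[
\int(\partial_{\mathbf s}U)^2+|\xi|\d\Hh^1=\int T\bn\cdot\bn\d\Hh^1=(G^+-G^-)\cdot\bn+o(1)\le c_0m\gamma+o(1).
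\]
We let $j\to\infty$ and then $\gamma\to0$. Since $w$ is arbitrary, Fatou's lemma shows that $\partial_xU_\infty=0$ and $|\nabla U_\infty|^2=2W(U_\infty)$. Thus $U_\infty=\pm q(y)$.

For large $x$, the zero set in $\Sigma$ therefore consists of a fixed number $k$ of graphs. Their slopes tend to zero and their mutual distances tend to infinity. Let $Z(x)$ be the set of their heights.

{\bf Step 2.} Using a cut-off function of $y/x$, we define $V$ equal to $U$ for $|y|\le\beta x$ and to the limiting values $\pm1$ for $|y|\ge2\beta x$. Then $\Delta V-W'(V)$ and its gradient are $O(e^{-cx})$. All norms below are taken in the variable $y$, and $\|\cdot\|$ is the $L^2$-norm. Set
\[
P(x)=\|V_x\|^2,\qquad\mathcal I(V)=\int_\R\tfrac12V_y^2+W(V)\d y,\qquad\bar V=\operatorname{sgn}(V)\,q(\dist(y,Z(x))).
\]
By \eqref{eq flux end},
\begin{equation}\label{eq hamiltonian}
\mathcal I(V)-\tfrac12P=c_0m+O(e^{-cx}).
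\end{equation}
Step 1 and \eqref{eq decay} give $P\to0$ and $\|V-\bar V\|_{W^{1,2}}\to0$. Hence $k=m$. Since $\bar V$ consists of pieces of $m$ optimal profiles, $\mathcal I(\bar V)\le c_0m$.

The operator $-\partial_y^2+W''(q)$ is non-negative, and $0$ is a simple isolated eigenvalue with eigenfunction $q'>0$. Its quadratic form is therefore coercive on functions vanishing at $0$. We localise near the points of $Z(x)$ with a quadratic partition of unity whose derivatives tend to zero. For every function $a$ with $\|a-W''(\bar V)\|_\infty=o(1)$, this gives
\begin{equation}\label{eq form}
\int\varphi_y^2+a\varphi^2\d y\ge\begin{cases}-o(1)\|\varphi\|^2&\text{for all }\varphi\in W^{1,2}(\R),\\ c\|\varphi\|^2&\text{if }\varphi=0\text{ on }Z(x).\end{cases}
\end{equation}

Taylor's formula with $\varphi=\bar V-V$ yields
\[
c_0m\ge\mathcal I(\bar V)\ge\mathcal I(V)-\|V_{yy}-W'(V)\|\,\|\varphi\|+c\|\varphi\|^2.
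\]
With \eqref{eq hamiltonian} and the equation, we get $P\le C\|V_{xx}\|^2+Ce^{-cx}$. Differentiating the equation and using \eqref{eq form} once more,
\[
\tfrac12P''=\|V_{xx}\|^2+\int V_{xy}^2+W''(V)V_x^2\d y+O(e^{-cx})\ge cP-Ce^{-cx}.
\]
Since $P\to0$, the maximum principle shows that $P$ decays exponentially. So $V(x,\cdot)$ converges exponentially in $L^2$, and by interpolation uniformly with two derivatives. Then $Z(x)$ stays bounded, which forces $m=1$. The limit is $\pm q(y-t)$ by Step 1. Finally, the order is even because $U$ changes sign across each end.
\end{proof}

\subsection{Auxiliary Results II}\label{section aux2}

In this section $\mu$ is an elastic varifold. A \emph{bundle} of $\mu$ over an interval $I$ is a family of $1$-Lipschitz functions $y_1\le\dots\le y_m$ on $I$, in some orthonormal coordinates, with the following property. On an open set containing the graphs over the interior of $I$, the measure $\mu$ is the sum of the length measures of the graphs. We call the graphs \emph{sheets} and put
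\[
\bt_i=\frac{(1,y_i')}{\sqrt{1+y_i'^2}},\qquad h_i=H(x,y_i(x))\sqrt{1+y_i'^2},\qquad\bF=\sum_{i=1}^m\bt_i.
\]
The individual tangents may jump where sheets meet. The next lemma shows that, once the sheets are parallel, only curvature can make their tangents differ.

\begin{lemma}\label{lemma flux}
The flux $\bF$ has an absolutely continuous representative, and $\bF'=\sum_ih_i$. If $|\bF(x_0)|=m$, then for all $i$ and almost all $x$,
\begin{equation}\label{eq spread}
\Big|\bt_i(x)-\frac{\bF(x_0)}m\Big|\le2\,\Big|\int_{x_0}^x\sum_l|h_l|\Big|.
\end{equation}
\end{lemma}

\begin{proof}
The first claim is the definition of $H$, tested with functions which depend only on $x$ near the sheets. For the second, let $\be=\bF(x_0)/m$ and, say, $x>x_0$. Let $D$ be the essential supremum of $\max_i|\bt_i-\be|$ on $(x_0,x)$. Since $h_i\perp\bt_i$, almost every $x'\in(x_0,x)$ satisfies
\[
\frac12\sum_i|\bt_i(x')-\be|^2=m-\bF(x')\cdot\be=\int_{x_0}^{x'}\sum_ih_i\cdot(\bt_i-\be)\le D\int_{x_0}^x\sum_i|h_i|.
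\]
Taking the essential supremum over $x'$ proves the claim.
\end{proof}

\begin{lemma}\label{lemma flat}
Let $\mu^k$ be elastic varifolds with $\W(\mu^k)\to0$ which converge to $m\Hh^1|_{\{y=0\}}$ in a neighbourhood of $R=[a,b]\times[-h,h]$. For large $k$, the restriction of $\mu^k$ to $R$ is a bundle with $m$ sheets, and their Lipschitz constants tend to zero.
\end{lemma}

\begin{proof}
We work in a slightly larger rectangle, in which the supports converge to the axis. Let $\bn$ be a unit vector with first component $n_1>0$. For lines $\{z\cdot\bn=s\}$ meeting the axis near $[a,b]$, set
\[
\bF_\bn(s)=\sum_{z\cdot\bn=s}\theta(z)\operatorname{sgn}(\bt\cdot\bn)\,\bt(z).
\]
We test the first variation with functions of $z\cdot\bn$ and use the coarea formula. This shows that the essential oscillation of $\bF_\bn$ is at most $\int|H|\d\mu^k\to0$. By varifold convergence, its averages tend to $(m,0)$. So $\sum\theta|\bt\cdot\bn|=\bF_\bn\cdot\bn\le mn_1+o(1)$ on almost every such line, and hence $|\bt\cdot\bn|\le mn_1+o(1)$ holds $\mu^k$-almost everywhere.

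As $n_1$ can be taken arbitrarily small, there are $\delta_k\searrow0$ such that almost all tangents of $\mu^k$ have slope at most $\delta_k$ in absolute value. Taking $\bn=(1,0)$, we see that almost every vertical slice has exactly $m$ points, counted with multiplicity.

Fix a large $k$ and a point $p$ of the support. All directions of a tangent cone at $p$ have slope at most $\delta_k$, and their number $N(p)$ is bounded independently of $k$. They sum to zero, so exactly $N(p)/2$ of them point to either side. Near $p$, the support lies in the double sector of slope $2\delta_k$ with vertex $p$. The flux through vertical slices of this sector is continuous, and at $p$ it equals the flux of the tangent cone. Thus almost every nearby slice of the sector has $N(p)/2$ points.

It follows that \emph{every} vertical line meets the support in finitely many points, whose weights $N(p)/2$ add up to $m$. List their heights with these weights as $y_1(x)\le\dots\le y_m(x)$. The same count inside each double sector shows that $|y_i(x')-y_i(x)|\le2\delta_k|x'-x|$ for all $x'$ close to $x$. As this holds at every $x$, the functions $y_i$ are $2\delta_k$-Lipschitz. They form a bundle because $\mu^k=\frac12N\Hh^1|_{\spt\mu^k}$.
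\end{proof}

\begin{lemma}\label{lemma star}
At each $p\in\spt\mu$ the tangent cone is unique. Near $p$, the measure $\mu$ is a sum of bundles, one for each distinct direction $\be$ of the cone. In coordinates with $p=0$ and $\be=(1,0)$, this bundle lies over an interval $[0,r]$ and its number of sheets is the multiplicity of $\be$. Moreover $y_i(0)=0$, and $y_i'(x)$ has essential limit $0$ as $x\to0$. If $H=0$, then $\mu$ agrees with its tangent cone near $p$.
\end{lemma}

\begin{proof}
Let $p=0$ and $N=N(0)$. By compactness of blow-ups and Lemma \ref{lemma flat}, on every small annulus $B_{4\rho}\setminus B_{\rho/4}$ the measure $\mu$ is a sum of $N$ almost radial Lipschitz curves. The number of curves through a point $z$ is $N(z)/2$, so these descriptions can be joined along circles. In a punctured ball, $\mu$ is therefore a sum of $N$ curves parametrised by the radius. Their outward tangents $\bt_i$ differ from $z/|z|$ by $o(1)$ as $|z|\to0$.

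Suppose that $\mu^{0,\rho_k}\wto\bC$, where $\bC$ has distinct directions $\be_a$ with multiplicities $m_a$. Choose disjoint open sectors $\Sigma_a$ around them. Let $(\rho_k',\rho_k]$ be the maximal interval of radii on which all curves remain in these sectors. For large $k$ it contains $[\rho_k/2,\rho_k]$, and $m_a$ of the curves lie in $\Sigma_a$.

We test the first variation with radial functions in $\Sigma_a$. This shows that the sum of the $m_a$ tangents varies on $(\rho_k',\rho_k]$ by at most $\int_{B_{\rho_k}}|H|\d\mu=o(1)$. The sum is therefore $m_a\be_a+o(1)$. As it consists of $m_a$ unit vectors, each of them is $\be_a+o(1)$, and so is $z/|z|$ along the curves. Thus the curves stay away from the sides of the sectors, and $\rho_k'=0$.

Letting $k\to\infty$, we find that $\bt_i\to\be_a$ at the origin. This gives uniqueness, and ordering the curves in each sector gives the bundles. The last claim follows from \eqref{eq spread}.
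\end{proof}

The next proposition removes all but finitely many junctions without creating new types of junction and, in the limit, without increasing the energy.

\begin{prop}\label{prop network}
Let $\mu$ have compact support. There are networks $\Net_k$, all of whose vertex cones are tangent cones of $\mu$, such that
\begin{equation}\label{eq approx}
\mu_{\Net_k}\wto\mu,\qquad\spt\mu_{\Net_k}\to\spt\mu\text{ in Hausdorff distance},\qquad\limsup_{k}\W(\Net_k)\le\W(\mu).
\end{equation}
\end{prop}

\begin{proof}
{\bf Step 1.} We write $\mu$ as a finite sum of bundles. Cover $\spt\mu$ by finitely many relatively open sets $O_1,\dots,O_n$, each a union of the sheets from Lemma \ref{lemma star} over half-open intervals $[0,r)$. Their centres and relative boundary points form a finite set $Z$.

Cut each bundle of $O_a$ at the abscissae of the points of $Z$. Over a resulting open interval, each sheet is connected and avoids $Z$. For every $b$, it thus lies either in $O_b$ or outside it. We keep the sheets which lie outside $\bigcup_{b<a}O_b$. They are disjoint from the discarded ones, so they form a bundle. The bundles obtained in this way add up to $\mu$.

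By Lemma \ref{lemma star}, the derivative of each sheet has essential one-sided limits $y_i'(x\pm)$ at every point, including the end points. The outgoing tangents of all sheets at a point $p$ form the tangent cone at $p$.

{\bf Step 2.} Fix one bundle over a compact interval $I$, and let $\omega=\sum_i|h_i|^2(1+y_i'^2)^{-1/2}$. Its energy is $\int_I\omega$. For $J=[a,b]\subset I$, let $p_i$ be the cubic polynomial with
\[
p_i(a)=y_i(a),\qquad p_i(b)=y_i(b),\qquad p_i'(a)=y_i'(a+),\qquad p_i'(b)=y_i'(b-).
\]
Let $Q(J)$ be the total elastica energy of the graphs of the $p_i$ over $J$. We claim that for \emph{every} $t\in I$ and all sufficiently short $J$ with end point $t$,
\begin{equation}\label{eq rough}
Q(J)\le C\int_J\omega,\qquad\|p_i'-y_i'\|^2_{L^\infty(J)}\le C|J|\int_J\omega,
\end{equation}
where $C$ depends only on $m$.

Say that $t$ is the left end point, and group the sheets by the value of $(y_i(t),y_i'(t+))$. Different groups are disjoint immediately to the right of $t$. So each group is a bundle there, and Lemma \ref{lemma flux} applies to it with $x_0=t$. It gives $|y_i'-y_i'(t+)|\le D$ on $J$, where $D=C(|J|\int_J\omega)^{1/2}$. The interpolation formula then yields $|p_i'-y_i'(t+)|\le CD$ and $|p_i''|\le CD/|J|$. This proves \eqref{eq rough}.

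{\bf Step 3.} We claim that for \emph{almost every} $t$ and intervals $J$ with end point $t$,
\begin{equation}\label{eq sharp}
Q(J)=\int_J\omega+o(|J|).
\end{equation}
For $A\subset\{1,\dots,m\}$, let $Z_A$ be the set on which the functions $y_i$, $i\in A$, coincide. Their derivatives coincide almost everywhere on $Z_A$. Let $t$ be a Lebesgue point of $\omega$ and of all $y_i'$ and $h_i$, and a density point of every $Z_A$ containing it.

Let $A$ index all sheets through one point $p$ above $t$. They form a bundle near $t$. Its flux $\bF_A$ is differentiable at $t$, and $|\bF_A|=|A|$ almost everywhere on $Z_A$. For $x$ near $t$ we can thus find $x_0$ with $|\bF_A(x_0)|=|A|$ and $|x-x_0|=o(|x-t|)$. As $t$ is a Lebesgue point, the right hand side of \eqref{eq spread} is $o(|x-t|)$. For $i\in A$ and almost every $x$, we get
\[
\bt_i(x)=\frac{\bF_A(x_0)}{|A|}+o(|x-t|)=\bt_i(t)+(x-t)\,h_i(t)+o(|x-t|).
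\]
Hence $y_i'(x)=y_i'(t)+b\,(x-t)+o(|x-t|)$ for a number $b$ with $|b|=|H(p)|(1+y_i'(t)^2)^{3/2}$. The interpolation reproduces quadratic polynomials, so $p_i''=b+o(1)$ on $J$. Therefore $Q(J)=|J|\,\omega(t)+o(|J|)$, which is \eqref{eq sharp}.

{\bf Step 4.} Let $\eta>0$. Choose an open set $O$ which contains the exceptional points of Step 3 and satisfies $\int_{O\cap I}\omega<\eta$. For each $t\in I$ choose $\delta(t)\in(0,\eta)$ such that every $J$ with end point $t$ and $|J|<\delta(t)$ satisfies \eqref{eq rough}. We also require that $J\subset O$ if $t$ is exceptional, and that $Q(J)\le\int_J\omega+\eta|J|$ otherwise.

By Cousin's lemma, $I$ has a finite partition into intervals $J$, each containing a point $t$ with $|J|<\delta(t)$. Splitting each interval at $t$, we may assume that $t$ is an end point. Then
\[
\sum_JQ(J)\le\int_I\omega+\eta|I|+C\eta.
\]
By \eqref{eq rough}, the piecewise cubic functions converge to the $y_i$ in $W^{1,\infty}(I)$ as $\eta\to0$.

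We do this for all bundles and take the cubic arcs as edges. All end points at the same location form one vertex. Every sheet through such a location has been cut there, and its one-sided tangents have been preserved. So the cone of the vertex is the tangent cone of $\mu$.
\end{proof}

We call a network \emph{elementary} if its vertices are distinct points with cones in $\J_0$, and its edges are smooth, straight near their ends, and free of intersections and self-intersections except at their end points.

\begin{lemma}\label{lemma elementary}
If $\mu\in\A$, then \eqref{eq approx} holds for a sequence of elementary networks. If $\spt\mu$ is connected, they can be chosen connected.
\end{lemma}

\begin{proof}
We modify the networks from Proposition \ref{prop network}.

{\bf Step 1.} Consider a vertex $p$ whose cone lies in $\J_{l+1}$. This cone is the asymptotic cone of a straight net $\mathcal M$ with vertex cones in $\J_l$. Replace $p$ by the vertices and segments of $p+\lambda\mathcal M$. Each edge end $\gamma_i$ at $p$ corresponds to a half-line of $\mathcal M$ with the same direction, starting at some vertex $a_i$. We attach $\gamma_i$ to $p+\lambda a_i$ by replacing it with $\gamma_i+\lambda\chi a_i$, where $\chi$ is a fixed cut-off function equal to $1$ near this end and $0$ near the other.

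As $\lambda\to0$, the old edges converge in $W^{2,2}$. The new ones are straight and shrink to $p$. After finitely many such replacements, all vertex cones lie in $\J_0$.

{\bf Step 2.} By small translations of the same kind, we make the vertices distinct. Next we approximate each edge in $W^{2,2}$ by a smooth curve which is straight near its ends, keeping the end points and end tangents. The directions at a vertex are distinct by Lemma \ref{lemma ends}, so short initial segments meet only at vertices.

After a small generic perturbation of the remaining parts, the edges avoid the vertices in their interiors and meet in finitely many transversal double points. We straighten both branches near each double point, which is an arbitrarily small change in $W^{2,2}$. Declaring the double points to be vertices gives an elementary network, by \eqref{eq crossing}.

{\bf Step 3.} Let $\spt\mu$ be connected, and let the network be within Hausdorff distance $\eta$ of it. For a component of length $\ell$ and energy $w$, testing the first variation with the position vector gives $\ell\le\ell\,(\ell w)^{1/2}$. Thus $\ell+w\ge2$, and the number of components is bounded independently of $\eta$.

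If there are several components, two of them are at distance at most $2\eta$. A rigid motion of size $O(\eta)$ applied to one of them makes two of their edges cross transversally, and does not change the energy. We repeat Step 2 with perturbations so small that this crossing persists. This reduces the number of components. A bounded number of repetitions gives a connected network, with total displacement $O(\eta)$.
\end{proof}

\subsection{Proof of the Main Results}\label{section main proofs}

We call a measure \emph{free} if it is the limit of the measures $\mu_j$ of phase fields with $\eps_j\to0$ and $\W_{\eps_j}(u_j)\to0$. By Proposition \ref{prop compactness}, free measures are elastic varifolds with $H=0$. By diagonal arguments, limits of free measures are free. The scaling of $\W_\eps$ shows in the same way that all tangent cones of the limit in Proposition \ref{prop compactness} are free.

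\begin{prop}\label{prop descent}
Let $\bC$ be a free cone of order $N$ which is not a multiple of a line. Then either $\bC\in\J_0$, or $\bC$ is the asymptotic cone of a straight net whose vertex cones are free and of order less than $N$.
\end{prop}

\begin{proof}
We find the smallest scale above which the phase fields resemble $\bC$, show that the directions of the rays cannot drift above that scale, and then blow up.

Let $\mu_j\wto\bC$ with $\W_{\eps_j}(u_j)\to0$. Let $\be_a$ be the distinct directions of $\bC$, with multiplicities $m_a$. Since $\sum m_a\be_a=0$ and $\bC$ is not a multiple of a line, we have $2m_a<N$ for all $a$.

Choose closed sectors $\Sigma_a$ around the $\be_a$ which meet only at the origin, and let $\Sigma$ be their union. Let $\chi_a$ be smooth and $0$-homogeneous on $\R^2\setminus\{0\}$, equal to $1$ near $\Sigma_a$ and to $0$ near the other sectors. There is $\beta\in(0,1/3)$ such that $B_{3\beta|z|}(z)\cap\Sigma=\emptyset$ whenever $\nabla\chi_a(z)\ne0$. Fix $\delta\in(0,1)$ with $2\delta<\beta c_{\tau_0}$.

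{\bf Step 1.} Call $(p,r)\in\overline B_1\times[\eps_j,1]$ \emph{conical} for $j$ if
\begin{equation}\label{eq conical}
|\mu_j^{p,s}(B_1)-N|\le\tfrac12\quad\text{and}\quad\mu_j^{p,s}(B_1\setminus\Sigma)\le\delta\qquad\text{for all }s\in[r,1].
\end{equation}
For fixed $r$, the pair $(0,r)$ is conical for all large $j$. Choose conical pairs $(p_j,r_j)$ such that $r_j$ is less than twice the infimum of all conical radii. Then $r_j\to0$.

A limit point $p$ of $(p_j)$ satisfies $\bC(\overline B_s(p))\ge(N-\frac12)s$ for all small $s$. Since $2m_a\le N-1$, this forces $p=0$. Thus $p_j\to0$.

{\bf Step 2.} We claim that, along any subsequence,
\begin{equation}\label{eq neck}
s_j\le1\text{ and }s_j/r_j\to\infty\qquad\Longrightarrow\qquad\mu_j^{p_j,s_j}\wto\bC.
\end{equation}
This is clear if $s_j$ stays away from zero. So assume that $s_j\to0$ and $\mu_j^{p_j,s_j}\wto\nu$. The measure $\nu$ is free. The ratio $\nu(B_s)/s$ is monotone and lies in $[N-\frac12,N+\frac12]$. Its limits at $0$ and $\infty$ are orders of cones, hence both equal $N$. So $\nu$ is a cone of order $N$. As $\delta<1$, all its rays lie in $\Sigma$.

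To locate these rays, move the origin to $p_j$. Take a smooth function $\psi$ equal to $1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty)$, and set $\psi_j(z)=\psi(|z|)-\psi(|z|/s_j)$. Then
\begin{equation}\label{eq balance}
\int\chi_a\,T_j\nabla\psi_j+\int\psi_j\,T_j\nabla\chi_a=-\int\chi_a\psi_j\,v_j\nabla u_j\longrightarrow0,
\end{equation}
because $\W_{\eps_j}(u_j)\to0$ and $\mu_j(B_1)$ is bounded. By the convergence of the stress at the scales $1$ and $s_j$, the first integral tends to $c_0(\bF_a-m_a\be_a)$. Here $\bF_a$ is the sum of the directions of $\nu$ in $\Sigma_a$.

The second integral measures the force which leaks through the sides of the sector. Let $s_j/8\le|z|\le1/4$ and $\nabla\chi_a(z)\ne0$. By \eqref{eq conical}, we have $\mu_j(B_{3\beta|z|}(z))\le2\delta|z|$. For large $j$, Lemma \ref{lemma basic}(2) and the choice of $\delta$ give $|u_j|>1-\tau_0$ on $B_{2\beta|z|}(z)$. Lemma \ref{lemma basic}(3) then yields
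\[
\mu_j(B_{\beta|z|}(z))\le C\eps_j.
\]
A dyadic annulus of radius $s$ thus contributes at most $C\eps_j/s$ to the second integral. Summing over the annuli bounds it by $C\eps_j/s_j\to0$.

We conclude from \eqref{eq balance} that $\bF_a=m_a\be_a$. So $\Sigma_a$ contains at least $m_a$ rays of $\nu$. As $\sum m_a=N$, it contains exactly $m_a$, and all of them have direction $\be_a$. This proves \eqref{eq neck}.

{\bf Step 3.} Suppose that $r_j/\eps_j$ is bounded along a subsequence. By Lemma \ref{lemma basic}(1), $u_j(p_j+\eps_j\,\cdot)$ subconverges in $W^{2,2}_{loc}$ to an entire solution $U$. Given $R_k\to\infty$, we apply \eqref{eq neck} at the scales $R_k\eps_{j_k}$, where $j_k\to\infty$ sufficiently fast. This shows that the measures of $U(R_k\,\cdot)$ converge to $\bC$. Hence $\bC\in\J_0$.

{\bf Step 4.} Otherwise $r_j/\eps_j\to\infty$, and $\mu_j^{p_j,r_j}$ subconverges to a free measure $\nu$. The same diagonal argument shows that $\nu^{0,R}\wto\bC$ as $R\to\infty$.

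By Lemma \ref{lemma flat}, outside a compact set $\nu$ consists of one bundle with $m_a$ sheets for each direction $\be_a$. Its flux is constant and tends to $m_a\be_a$ at infinity. So its sheets are half-lines with direction $\be_a$. By Lemma \ref{lemma star}, $\nu$ is locally a finite sum of segments. It is therefore the measure of a straight net with asymptotic cone $\bC$, whose vertex cones are tangent cones of $\nu$. These cones are free, and by monotonicity they have order at most $N$.

If the order at some point $p$ were $N$, then $\nu$ would be a cone with vertex $p$, and hence the translate of $\bC$ by $p$. Put $p_j'=p_j+r_jp$. For every sequence $s_j\in[r_j/2,1]$ we would have $\mu_j^{p_j',s_j}\wto\bC$. This follows from the form of $\nu$ if $s_j/r_j$ is bounded, and from \eqref{eq neck} if $s_j/r_j\to\infty$. Then $(p_j',r_j/2)$ would be conical for large $j$, contrary to the choice of $r_j$.
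\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem lower}]
Multiples of a line are admissible. By Proposition \ref{prop descent} and induction on the order, every free cone is admissible. The theorem now follows from Proposition \ref{prop compactness}, since the tangent cones of $\mu$ are free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem upper}]
We have $\lambda\overline\Omega\subset\Omega$ for $0<\lambda<1$. By Lemma \ref{lemma elementary}, a dilation, a diagonal argument and the lower bound in Proposition \ref{prop compactness}, it suffices to treat $\mu=\mu_\Net$ for an elementary network $\Net$ in $\Omega$.

All vertices have even order. We can therefore assign signs to the components of the complement such that the two sides of every edge have opposite signs and the unbounded component has sign $-1$. For each vertex $p$ choose an entire solution $U_p$ with the cone of $p$. Since $W$ is even, we may assume that its signs at infinity agree with those assigned around $p$. Fix $r>0$ such that the balls $B_{3r}(p)$ are disjoint, lie in $\Omega$, and meet the network only in straight initial segments.

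Near an edge, use the arc length $s$ of the closest point and the signed distance $d$, taken positive on the positive side. By Lemma \ref{lemma ends}, for each end of the edge there is a number $t_0$ such that
\[
U_p\big((z-p)/\eps\big)=q(d/\eps-t_0)+O(e^{-c/\eps})
\]
in $C^2$ near that end in $B_{2r}(p)\setminus B_r(p)$. Choose a smooth function $t(s)$ which takes these two values in the respective balls $B_{3r}(p)$.

We define $u_\eps$ by combining the following functions with a fixed partition of unity:
\begin{itemize}
\item $U_p((z-p)/\eps)$ in $B_{2r}(p)$;
\item $q(d/\eps-t(s))$ in a thin neighbourhood of each edge, outside the balls $B_r(p)$;
\item the assigned signs away from the network.
\end{itemize}
Then $u_\eps\in X$, and the functions being combined differ by $O(e^{-c/\eps})$ in $C^2$ on the overlaps. The first and third functions have $v_\eps=0$. For the second, $\nabla s\perp\nabla d$ gives
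\[
v_\eps=-q'\,\Delta d+O(\eps)\,(|q'|+|q''|),
\]
where $q'$ and $q''$ are evaluated at $d/\eps-t(s)$. On the edge, $|\Delta d|$ is the absolute value of the curvature, and $\int_\R q'^2=c_0$. Hence $\W_\eps(u_\eps)\to\W(\Net)$. The convergence $\mu_\eps\wto\mu_\Net$ follows along the edges from the same change of variables, and near the vertices from the definition of $\J_0$.
\end{proof}

In the next two proofs we use a simple observation. If every vertex cone of a straight net is a sum of lines, we can pair opposite edges at each vertex. The net then splits into full lines, so its asymptotic cone is again a sum of lines.

\begin{proof}[Proof of Theorem \ref{theorem cones}]
(1) The number of half-lines in a net is the sum of the orders of its vertices minus twice the number of segments. So evenness follows from Lemma \ref{lemma ends} by induction. A sum of two cones is the asymptotic cone of a net with two vertices and no segments.

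For limits, it suffices to show that every admissible cone $\bC$ is free. Join short initial segments of its rays in pairs by smooth arcs in $\Omega\setminus\{0\}$. The resulting varifold has tangent cone $\bC$ at the origin, and sums of lines elsewhere. It belongs to $\A$, and Theorem \ref{theorem upper} shows that $\bC$ is free.

(2) Two or four unit vectors with sum zero form opposite pairs. If $\bC\in\J\setminus\J_0$ has order six and is not a multiple of a line, then by Proposition \ref{prop descent} it is the asymptotic cone of a net with vertices of order two or four. Hence it is a sum of lines. The converse is clear.

(3) The cone $2\mathbf Y$ is not a sum of lines. It does not belong to $\J_0$, by Lemma \ref{lemma ends}. Now use (2) and the closedness of $\J$.

(4) By (3), the sum of $\mathbf Y$ and a slightly rotated copy of $\mathbf Y$ is not admissible. Close off its three narrow sectors by disjoint smooth arcs in $\Omega$, and let $E$ be the union of the three resulting petals. Then $\mu_E=\Hh^1|_{\partial E}$ is an elastic varifold outside $\A$. Every $\mu\in\A(\chi_E-\chi_{E^c})$ satisfies $\mu\ge\mu_E$ and $\mu\neq\mu_E$, so it has larger mass. By locality, $\W(\mu)\ge\W(\mu_E)$. The claim follows because the minimum in Theorem \ref{theorem gamma} is attained or infinite.
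\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem sg}]
By Lemma \ref{lemma ends}, a cone in $\J_0$ comes from a solution with finitely many ends, each exponentially asymptotic to an optimal profile. For the sine-Gordon potential, Liu and Wei \cite{LW} proved that the directions of the ends of such a solution form opposite pairs; a complete proof of this fact is also given in \cite{CM}. By the observation above, $\J$ consists of the sums of lines.

Let $\mu\in\A$. Pairing opposite edges at the vertices, we split the networks of Proposition \ref{prop network} into closed regular $W^{2,2}$-curves. A closed curve of length $\ell$ has elastica energy at least $4\pi^2/\ell$. So the number of curves is bounded, and their lengths are bounded above and below. Their constant speed parametrisations subconverge weakly in $W^{2,2}$ and strongly in $C^1$, and the limiting curves represent $\mu$.

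Conversely, a finite sum of such curves is an elastic varifold whose tangent cones are sums of lines. The formula for $\W(\mu)$ follows from locality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem connected}]
{\bf Step 1.} Let $\E_{\eps_j}(u_j)$ be bounded, and let $\mu$ be a limit as in Theorem \ref{theorem lower}. Clearly $\mu$ has mass $S$. For the quartic potential, its support is connected by \cite{DLW}. We give an argument for general $W$.

Suppose that $\spt\mu$ is covered by two open sets $O_1,O_2$ of positive measure and positive distance. Outside their union $|u_j|\to1$ uniformly, so $d^{F(u_j)}\ge c>0$ on $O_1\times O_2$. We obtain a contradiction to $C_{\eps_j}(u_j)\to0$ once we show that
\begin{equation}\label{eq phi}
\liminf_j\frac1{\eps_j}\int\zeta^2\phi(u_j)>0\qquad\text{for }\zeta\in C_c^1(\R^2;[0,1])\text{ with }\int\zeta^2\d\mu>0.
\end{equation}
By $\xi_j\to0$ and Lemma \ref{lemma basic}(3), this holds with $\phi$ replaced by a function $0\le\phi_1\in C_c(-1,1)$ which equals $W$ on $[-1+\tau_0,1-\tau_0]$. Choose $\lambda>0$ with $\int(\phi-\lambda\phi_1)/\sqrt{2W}=0$. Then there is $g\in C^1_c(-1,1)$ with
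\[
\phi-\lambda\phi_1=\sqrt{2W}\,\big(\sqrt{2W}g\big)'=2Wg'+W'g.
\]
We test $v_j$ with $\zeta^2g(u_j)$, as in Lemma \ref{lemma basic}(3), and use $\xi_j\to0$. This gives $\eps_j^{-1}\int\zeta^2(\phi-\lambda\phi_1)(u_j)\to0$, which proves \eqref{eq phi}.

{\bf Step 2.} Conversely, let $\mu\in\A$ have mass $S$ and connected support. Since we will have to shrink $\mu$ into $\Omega$, we first lengthen it slightly.

In a bundle, take an interior abscissa at which the number of distinct heights is maximal. Nearby, any two sheets coincide or are disjoint. By Lemma \ref{lemma flux}, there is thus an open set in which $\mu$ is a single $W^{2,2}$-arc with constant multiplicity. At a Lebesgue point of its curvature, write it as a graph with $y(0)=y'(0)=0$ and $|y'(x)|\le C|x|$. If this point lies on $\partial\Omega$, then the tangent of the arc is the only supporting line of $\Omega$ there. In that case we choose the orientation so that $\overline\Omega$ is locally an epigraph.

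Replace $y$ by $y+M\ell^2\psi(x/\ell)$, where $0\le\psi\in C_c^\infty(-1,1)$ is non-zero. For small $\ell$ the arc stays in $\overline\Omega$, and its length increases by at least $(cM^2-C)\ell^3$. We fix $M$ so that this is positive. As $\ell\to0$, the change in energy tends to zero. So $\mu$ is approximated in measure and energy by elements of $\A$ with connected support and mass $S'>S$.

Apply Lemma \ref{lemma elementary} to these varifolds, and dilate the networks to length $S$. The dilation factors tend to $S/S'<1$, so the dilated networks eventually lie in $\Omega$. It therefore suffices to find a recovery sequence for a connected elementary network in $\Omega$ of length $S$.

{\bf Step 3.} Take $u_\eps$ from the proof of Theorem \ref{theorem upper}, and fix $\rho\in(\rho_1,\rho_2)$. The set $\{\phi(u_\eps)>0\}$ lies within distance $C\eps$ of the network, so it has area $O(\eps)$. Along each edge consider the curve $d=\eps(t(s)+q^{-1}(\rho))$. By Lemma \ref{lemma ends}, $F(u_\eps)$ vanishes on it outside the balls $B_{R\eps}(p)$, if $R$ is large. Joining these curves by segments near the vertices shows that $d^{F(u_\eps)}\le C\eps$ on $\{\phi(u_\eps)>0\}$. Hence $C_\eps(u_\eps)\le C\eps$.

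Finally, $u_\eps$ depends continuously on $\eps$, and $\hat u_\eps=u_{\eps/\lambda}(\cdot/\lambda)$ satisfies $S_\eps(\hat u_\eps)=\lambda S_{\eps/\lambda}(u_{\eps/\lambda})$. By the intermediate value theorem, there are $\lambda=\lambda_\eps\to1$ with $S_\eps(\hat u_\eps)=S$. For small $\eps$ we still have $\hat u_\eps\in X$ and $C_\eps(\hat u_\eps)\le C\eps$. As $\kappa<1$, we obtain $\E_\eps(\hat u_\eps)\to\W(\Net)$.

The $\Gamma$-limit now follows as in section \ref{section gamma}. The limit problem has a competitor, namely a small circle with suitable multiplicity. So $\inf\E_\eps$ is bounded, and the statement on minimisers follows from Step 1 and the recovery sequences.
\end{proof}

\section{Conclusions}\label{section conclusions}

In the plane, the standard diffuse Willmore functional converges to the elastica energy of varifolds. The potential enters the limit only through the set $\J_0$ of asymptotic cones of entire solutions. Three questions are not settled here.

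\begin{itemize}
\item We have not computed $\J_0$ for the quartic potential. For junctions of order six and higher, Theorem \ref{theorem gamma} reduces the variational problem to this question about the Allen--Cahn equation.

\item For $\kappa\ge1$, gaps of width $\eps$ in the transition layer are visible to the term $\eps^{-\kappa}C_\eps$. The lower bound in Theorem \ref{theorem connected} remains valid, but our recovery sequences need not be optimal.

\item In three dimensions, Willmore's energy is scale invariant and junctions occur along curves. Our arguments do not determine the $\Gamma$-limit at non-smooth sets in that case.
\end{itemize}

\begin{thebibliography}{99}

\bibitem{Al} W.~K. Allard, On the first variation of a varifold, \emph{Ann. of Math.} 95 (1972), 417--491.

\bibitem{AA} W.~K. Allard and F.~J. Almgren, The structure of stationary one dimensional varifolds with positive density, \emph{Invent. Math.} 34 (1976), 83--97.

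\bibitem{Be} G. Bellettini, Variational approximation of functionals with curvatures and related properties, \emph{J. Convex Anal.} 4 (1997), 91--108.

\bibitem{BDP} G. Bellettini, G. Dal Maso and M. Paolini, Semicontinuity and relaxation properties of a curvature depending functional in 2D, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1993), 247--297.

\bibitem{BM} G. Bellettini and L. Mugnai, Characterization and representation of the lower semicontinuous envelope of the elastica functional, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 21 (2004), 839--880.

\bibitem{BP} G. Bellettini and M. Paolini, Approssimazione variazionale di funzionali con curvatura, \emph{Seminario di Analisi Matematica}, Univ. Bologna, 1993.

\bibitem{Br} K.~A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton University Press, 1978.

\bibitem{BMO} E. Bretin, S. Masnou and \'E. Oudet, Phase-field approximations of the Willmore functional and flow, \emph{Numer. Math.} 131 (2015), 115--171.

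\bibitem{CM} O. Chodosh and C. Mantoulidis, The $p$-widths of a surface, \emph{Publ. Math. IH\'ES} 137 (2023), 245--342.

\bibitem{DG} E. De Giorgi, Some remarks on $\Gamma$-convergence and least squares method, in: \emph{Composite media and homogenization theory}, Birkh\"auser, 1991, 135--142.

\bibitem{DLW} P.~W. Dondl, A. Lemenant and S. Wojtowytsch, Phase field models for thin elastic structures with topological constraint, \emph{Arch. Ration. Mech. Anal.} 223 (2017), 693--736; arXiv:1507.01856.

\bibitem{ERR} S. Esedo\=glu, A. R\"atz and M. R\"oger, Colliding interfaces in old and new diffuse-interface approximations of Willmore-flow, \emph{Commun. Math. Sci.} 12 (2014), 125--147.

\bibitem{Gu} C. Gui, Symmetry of some entire solutions to the Allen--Cahn equation in two dimensions, \emph{J. Differential Equations} 252 (2012), 5853--5874.

\bibitem{HT} J.~E. Hutchinson and Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, \emph{Calc. Var. Partial Differential Equations} 10 (2000), 49--84.

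\bibitem{KLP} M. Kowalczyk, Y. Liu and F. Pacard, The space of 4-ended solutions to the Allen--Cahn equation in the plane, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 29 (2012), 761--781.

\bibitem{LM} G.~P. Leonardi and S. Masnou, Locality of the mean curvature of rectifiable varifolds, \emph{Adv. Calc. Var.} 2 (2009), 17--42.

\bibitem{LW} Y. Liu and J. Wei, Classification of finite Morse index solutions to the elliptic sine-Gordon equation in the plane, \emph{Rev. Mat. Iberoam.} 38 (2022), 355--432.

\bibitem{Mo1} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985), 679--684.

\bibitem{Mo2} L. Modica, The gradient theory of phase transitions and the minimal interface criterion, \emph{Arch. Ration. Mech. Anal.} 98 (1987), 123--142.

\bibitem{Mu} L. Mugnai, Gamma-convergence results for phase-field approximations of the 2D-Euler elastica functional, \emph{ESAIM Control Optim. Calc. Var.} 19 (2013), 740--753.

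\bibitem{NT} Y. Nagase and Y. Tonegawa, A singular perturbation problem with integral curvature bound, \emph{Hiroshima Math. J.} 37 (2007), 455--489.

\bibitem{RR} A. R\"atz and M. R\"oger, A new diffuse-interface approximation of the Willmore flow, \emph{ESAIM Control Optim. Calc. Var.} 27 (2021); arXiv:1910.14373.

\bibitem{RS} M. R\"oger and R. Sch\"atzle, On a modified conjecture of De Giorgi, \emph{Math. Z.} 254 (2006), 675--714.

\bibitem{Wa} K. Wang, Some remarks on the structure of finite Morse index solutions to the Allen--Cahn equation in $\R^2$, \emph{NoDEA} 24 (2017); arXiv:1506.00499.

\bibitem{Zw} C. Zwilling, \emph{The diffuse interface approximation of the Willmore functional in configurations with interacting phase boundaries}, Dissertation, TU Dortmund, 2018.

\end{thebibliography}

\end{document}
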